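\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\C{\mathbb{C}}
\def\e{\epsilon}
\def\mean{\mathcal{M}}
\def\loc{\mathrm{loc}}

\begin{document}

\title[Canonical K\"ahler-Einstein metrics]{Canonical K\"ahler-Einstein metrics on complete Hermitian manifolds with negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Hermitian manifold whose Chern-Ricci curvature is bounded above by a negative constant carries a canonical K\"ahler-Einstein metric with negative scalar curvature. No lower curvature bound is needed, and nothing is assumed about torsion, injectivity radius or pseudoconvexity. The metric is invariant under biholomorphisms and stochastically complete, and it is the complete K\"ahler-Einstein metric whenever one exists. An example shows that it need not be geodesically complete. We also obtain a canonical K\"ahler-Einstein metric on the regular part of any subvariety of a bounded pseudoconvex domain, with arbitrary singularities.
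\end{abstract}

\maketitle

\section{Introduction}

The purpose of this work is to construct K\"ahler-Einstein metrics on non-compact complex manifolds from an upper bound for the Ricci curvature alone.

We first fix the notation. Throughout, $M$ is a connected complex manifold of dimension $n\ge2$. A Hermitian metric $h$ is identified with its form $\sqrt{-1}h_{i\bar j}dz^i\wedge d\bar z^j$. The Ricci form of a smooth positive volume form $\Omega$ is $\Ric(\Omega)=-\ddb\log\Omega$, and the Chern-Ricci form of $h$ is $\Ric(h)=\Ric(h^n)$. A K\"ahler metric $g$ with $\Ric(g)=-g$ is the same thing as a volume form $e^U$ with
\begin{equation}\label{e-KE}
(\ddb U)^n=e^U,\qquad g=\ddb U>0 .
\end{equation}
An obvious necessary condition for solving \eqref{e-KE} is that $\Ric(h)\le-h$ for some Hermitian metric $h$.

For compact $M$ this condition is sufficient, by Aubin \cite{Aubin} and Yau \cite{Yau}. For non-compact $M$, Cheng and Yau \cite{CY} solved \eqref{e-KE} when $h$ is a complete K\"ahler metric of bounded geometry. Pseudoconvex domains were treated in \cite{CY} and by Mok and Yau \cite{MY}. Chau \cite{Chau} and Lott and Zhang \cite{LZ} used the K\"ahler-Ricci flow on manifolds of bounded curvature, and Wu and Yau \cite{WY} treated negatively pinched holomorphic sectional curvature. Huang, Lee and Tam \cite{HLT}, whose paper is our starting point, used the Chern-Ricci flow. They allow $h$ to be Hermitian with unbounded curvature, but require a lower bound for the bisectional curvature, bounds for the torsion, and an exhaustion function with bounded gradient and complex Hessian. Very recently Yin \cite{Yin} solved the problem for complete K\"ahler metrics with pointwise pinched negative Ricci curvature, which includes Ricci curvature between two negative constants.

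Each of these results uses either pseudoconvexity or further control of the curvature. It is natural to ask whether any such assumption is needed for a K\"ahler-Einstein metric to exist. Our main result is that none is.

\begin{thm}\label{t-main}
Let $(M^n,h)$ be a complete Hermitian manifold with $\Ric(h)\le-h$. Then $M$ carries a smooth K\"ahler metric $g$ with $\Ric(g)=-g$ and the following properties.
\begin{enumerate}
\item[(a)] $h_1^n\le g^n$ for every Hermitian metric $h_1$ with $\Ric(h_1)\le-h_1$. This determines $g$. In particular $g$ is independent of $h$ and is invariant under all biholomorphisms of $M$.
\item[(b)] If $M$ has a complete K\"ahler metric $g_1$ with $\Ric(g_1)=-g_1$, then $g=g_1$.
\item[(c)] $(M,g)$ is stochastically complete.
\end{enumerate}
\end{thm}

To our knowledge the existence of $g$ is new even when $h$ is K\"ahler. Property (c) says that Brownian motion does not leave $M$ in finite time. It is equivalent to the weak Omori-Yau maximum principle \cite{PRS}.

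\begin{rem}
The theorems of \cite{CY,HLT,Yin} produce geodesically complete metrics, and Theorem \ref{t-main} does not. In this generality it cannot: in Proposition \ref{p-example} we give a manifold which satisfies the hypothesis and has no complete K\"ahler-Einstein metric with negative scalar curvature. We make no claim about geodesic completeness when $h$ is K\"ahler. By (b), the existence of a complete solution of \eqref{e-KE} is a question about the single metric $g$.
\end{rem}

The proof uses negativity and completeness separately, and gives the following more general statement.

\begin{thm}\label{t-general}
The conclusions of Theorem \ref{t-main} hold on every $M$ such that
\begin{enumerate}
\item there is a Hermitian metric $h$, possibly incomplete, with $\Ric(h)\le-h$;
\item there is a smooth positive volume form $\Omega$ such that $-\Ric(\Omega)$ is a complete K\"ahler metric.
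\end{enumerate}
\end{thm}

Theorem \ref{t-main} is the case $\Omega=h^n$. Theorem \ref{t-general} also covers the negativity condition of \cite[Theorem 1.3]{HLT}, without the other assumptions made there. Indeed, suppose that $h_0$ is complete and $-\Ric(h_0)+\ddb v\ge\beta h_0$, with $v$ smooth and bounded and $\beta>0$. Then we may take $h=\beta e^{(v-\sup v)/n}h_0$ and $\Omega=h^n$. Under the full assumptions of \cite{HLT}, (b) identifies the limit of their flow with $g$.

A second motivation comes from singular spaces. Their regular parts are in general not pseudoconvex, and the curvature of the induced metric is in general unbounded. Monge-Amp\`ere equations on Stein spaces with isolated singularities were studied in \cite{DFS,GGZ}. Here no restriction on the singularities is needed.

\begin{cor}\label{c-singular}
Let $X$ be an irreducible analytic subset, of dimension $n\ge2$, of a bounded pseudoconvex domain in $\C^d$. Then the conclusions of Theorem \ref{t-main} hold on the regular part of $X$.
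\end{cor}

Let us describe the proof. We take $e^U$ to be the largest subsolution of \eqref{e-KE}. Envelopes of this kind are familiar from the theory of intrinsic measures \cite{Kob}, and the difficulty is to show that $U$ is smooth. Pluricanonical sections exhibit the complement of a divisor in $M$ as a Riemann domain over $\C^n$. Passing to its envelope of holomorphy adds only a set of zero capacity, a fact in the spirit of \cite{Grauert,DP}. On this flat and pseudoconvex space we apply a Legendre transform of Kiselman type \cite{Kis} to the mean values of $U$. Such transforms were used by Demailly \cite{Dem94} to regularize currents, and by Berman and Demailly \cite{BD} to study the Laplacian of envelopes. The main point here is that a suitable transform is again a subsolution of \eqref{e-KE}. This rests on an inequality of Szeg\H{o} type for determinants (compare \cite{WM}), and on a logarithmic barrier along the divisor as in Tsuji \cite{Tsuji}. By maximality the transform lies below $U$, and this bounds the Laplacian of $U$. The only curvature information used is that in (1) and (2).

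In Section 2 we construct the Riemann domains and their envelopes. Section 3 contains the a priori estimates. They are used in Section 4 to construct $g$ and to prove (a) and (b). In Section 5 we prove (c) and Corollary \ref{c-singular}, and give the example. Standard facts on subsolutions are in Appendix A, and the determinant inequality is in Appendix B.

\section{Pluricanonical coordinates and their envelopes}

From now on we assume conditions (1) and (2) of Theorem \ref{t-general}. We write psh for plurisubharmonic, and psh functions are not identically $-\infty$.

A {\it weight of degree $a$} is a collection $\varphi$ of functions $\varphi_z$, one for each holomorphic chart $z$, such that
$$
\varphi_z=\varphi_{z'}+a\log|\det(\partial z'/\partial z)|^2 .
$$
It is psh if the $\varphi_z$ are psh. A nonzero holomorphic section $s$ of $K_M^q$ gives the psh weight $\log|s|^2$ of degree $q$. A weight of degree one gives the volume form $e^\varphi=e^{\varphi_z}(\ddb|z|^2)^n$.

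In a chart, $L\varphi$ denotes the matrix $(\varphi_{i\bar j})$, also viewed as a Hermitian form. If $\varphi$ is only psh, it denotes the density of the absolutely continuous part. A {\it subsolution} is a psh weight of degree one with
$$
\det L\varphi\ge e^\varphi\quad\text{almost everywhere.}
$$
By (1), $\Theta=\log h^n$ is a smooth subsolution. By Lemma \ref{l-sub} there is a largest subsolution on $M$, which we call $U$. It is locally bounded, since $U\ge\Theta$.

\subsection{Pluricanonical sections}

Put $\theta=\ddb\Theta>0$. Since $M$ has a complete K\"ahler metric, the following holds \cite[Th\'eor\`eme 5.1]{Dem82}. Let $\varphi$ be a psh weight of degree $q-1$ with $\ddb\varphi\ge\theta$. Let $v$ be a $\bar\partial$-closed $(0,1)$ form with values in $K_M^q$ and $\int_M|v|_\theta^2e^{-\varphi}<\infty$. Then $v=\bar\partial u$ with
\begin{equation}\label{e-L2}
\int_M|u|^2e^{-\varphi}\le\int_M|v|^2_\theta\, e^{-\varphi}.
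\end{equation}
Both integrands are volume forms. Part (ii) of the next lemma is Demailly's approximation argument \cite{Dem92}.

\begin{lma}\label{l-sections}
\begin{enumerate}
\item[(i)] Given finitely many points of $M$, for large $m$ the holomorphic sections $s$ of $K_M^m$ with $\int_M|s|^2e^{-(m-1)U}<\infty$ take arbitrary $1$-jets at these points.
\item[(ii)] Let $\varphi$ be a psh weight of degree one. Put $q_j=j^2+j+1$ and
$$
\varphi_j=\frac1{q_j}\sup\Big\{\log|s|^2:\ s\in H^0(M,K_M^{q_j}),\ \int_M|s|^2e^{-j^2\varphi-j\Theta}\le1\Big\}.
$$
Then the $\varphi_j$ are locally uniformly bounded above, and $\varphi_j\to\varphi$ at every point where $\varphi>-\infty$.
\end{enumerate}
\end{lma}

\begin{proof}
(i) Let $\gamma\le0$ have compact support, be smooth away from the given points, and equal $(n+1)\log|z-p|^2$ near each given point $p$. For large $m$ we have $\ddb((m-1)\Theta+\gamma)\ge\theta$. Cut off local sections with the given jets, and correct them by \eqref{e-L2} with this weight. The correction is holomorphic near each point and has zero $1$-jet there. The required integral is finite because $\gamma\le0$ and $\Theta\le U$.

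(ii) On a coordinate ball $B$ of center $x$ and radius $r$, the mean value inequality gives
$$
|s(x)|^2\le Cr^{-2n}\exp\big(j^2\sup_B\varphi+j\sup_B\Theta\big).
$$
This gives the upper bound, and $\limsup\varphi_j(x)\le\varphi(x)$.

Now let $\varphi(x)>-\infty$ and fix $B$. By the Ohsawa-Takegoshi theorem \cite{OT}, there is a holomorphic $F$ on $B$ with $|F(x)|^2=e^{j^2\varphi(x)}$ and $\int_B|F|^2e^{-j^2\varphi}\le C$, where $C$ is independent of $j$. Cut off $F$ and correct it by \eqref{e-L2} with the weight $j^2\varphi+j\Theta+\gamma$, where $\gamma$ has its pole at $x$. For large $j$ we get a section $s$ with $s(x)=F(x)$ and $\int_M|s|^2e^{-j^2\varphi-j\Theta}\le Ce^{Cj}$. Hence $\liminf\varphi_j(x)\ge\varphi(x)$.
\end{proof}

Fix $p\in M$. By Lemma \ref{l-sections}(i) there are $m\ge2$ and sections $s_0,\dots,s_n$ of $K_M^m$ with
\begin{equation}\label{e-finite}
I_0:=\int_M\sum_i|s_i|^2e^{-(m-1)U}<\infty,
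\end{equation}
such that $s_0(p)\ne0$ and $f=(s_1/s_0,\dots,s_n/s_0)$ is a chart at $p$. The Jacobian $J=s_0^{n+1}df_1\wedge\dots\wedge df_n$ is holomorphic on $M$. Put
$$
S=s_0^{n-1}J\in H^0(M,K_M^{2nm+1}),\qquad R=\{S=0\},\qquad M'=M\setminus R.
$$
Then $p\in M'$, and $f:M'\to\C^n$ is a local biholomorphism.

{\it On $M'$ we use the chart $f$ unless another chart is indicated.} Sections and weights thus become functions. With $\ell=\log|s_0|^2$ and $\lambda=\log(1+|f|^2)$ we have
\begin{equation}\label{e-ell}
\log|S|^2=2n\ell,\qquad\log\sum_i|s_i|^2=\ell+\lambda,\qquad L\lambda\ge e^{-2\lambda}I .
\end{equation}

\subsection{The envelope of holomorphy}

By Lemma \ref{l-sections}(i), holomorphic functions separate the points of $M'$. So $M'$ is an open subset of its envelope of holomorphy $f:Y\to\C^n$. This is a connected Stein Riemann domain to which every holomorphic function on $M'$ extends \cite[Section 5.4]{Hor}. Since $s_0$ and $1/s_0$ extend, $\ell$ is pluriharmonic on $Y$.

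Let $B(x,r)\subset Y$ denote the lifted Euclidean ball centered at $x$, and let $\delta(x)$ be the largest radius for which it exists. By Oka's theorem, $-\log\delta$ is psh unless $Y=\C^n$.

\begin{lma}\label{l-envelope}
\begin{enumerate}
\item[(i)] A sequence in $M'$ which converges in $M$ to a point of $R$ leaves every compact subset of $Y$.
\item[(ii)] Every psh weight of positive degree on $M$, viewed as a function on $M'$, extends to a psh function on $Y$.
\item[(iii)] There are locally Lipschitz functions $0\le\chi_j\le1$ on $Y$, with support in $M'$, such that $\chi_j\to1$ on $M'$ and $\nabla\chi_j\to0$ in $L^2_{\loc}(Y)$. The set $Y\setminus M'$ has measure zero.
\end{enumerate}
\end{lma}

\begin{proof}
(i) Choose a section $s$ of some $K_M^q$ which is nonzero at the limit point. The function $s^{2nm+1}/S^q$ extends holomorphically to $Y$ and tends to infinity along the sequence.

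(ii) The restriction $\mathcal O(Y)\to\mathcal O(M')$ is an isomorphism of Fr\'echet spaces. So for each compact $K\subset Y$ there is a compact $K'\subset M'$ with $\sup_K|F|\le C\sup_{K'}|F|$ for all $F\in\mathcal O(Y)$. Applying this to the powers of $F$ shows that $C=1$ works.

We may assume that the weight $\varphi$ has degree one. Extend the sections in Lemma \ref{l-sections}(ii) to $Y$, and define $\varphi_j$ on $Y$ by the same supremum. These functions are locally uniformly bounded above on $Y$. The upper semicontinuous regularization of $\limsup\varphi_j$ is psh on $Y$ and equals $\varphi$ on $M'$.

(iii) Let $d_0$ be the distance from a fixed point in the complete metric $\ddb\log\Omega$ of (2). Put $\chi_j=\min\{1,(2-d_0/j)^+\}$. Its support is compact in $M$, so by (i) it meets $M'$ in a closed subset of $Y$. Hence $\chi_j|_{M'}$, extended by zero, is locally Lipschitz on $Y$. Its Euclidean gradient satisfies
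$$
|\nabla\chi_j|^2\le Cj^{-2}\tr L(\log\Omega)\quad\text{on }M'.
$$
By (ii), $\log\Omega$ extends to a psh function on $Y$, whose Laplacian has locally finite mass. So $\nabla\chi_j\to0$ in $L^2_{\loc}(Y)$. The limit of $\chi_j$ is the characteristic function of $M'$. It has zero gradient on the connected manifold $Y$, so it equals $1$ almost everywhere.
\end{proof}

We record some consequences. The extensions in (ii) are unique, and we keep the same names for them. Inequalities between psh functions pass from $M'$ to $Y$. The function $U$ is a subsolution on $Y$, so $Y\ne\C^n$ by Lemma \ref{l-sub}(ii). By (i), gluing $M$ and $Y$ along $M'$ gives a Hausdorff manifold $M\cup Y$.

We also need to know how fast $\delta$ can decay near $R$. Fix the constants
$$
k=2n+1,\qquad\alpha=2nk+1 .
$$

\begin{lma}\label{l-radius}
Let $(P,z)$ be a small coordinate ball in $M$ centered at $x_0\in R$. There is $\e_0>0$ such that for all $x\in M'$ near $x_0$, the ball $B(x,\e_0|S_z(x)|^{2k})$ exists and lies in $P\setminus R$.
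\end{lma}

\begin{proof}
We work in the chart $z$, where $s_i$, $J$ and their derivatives are bounded. Let $\tau=|S_z(x)|$, which is small. On the $z$-ball of radius $C^{-1}\tau$ about $x$ we have $|S|\ge\tau/2$, and hence $|s_0|\ge C^{-1}\tau$. On this ball
$$
|Df|\le C\tau^{-2},\qquad|D^2f|\le C\tau^{-3},\qquad|\det Df|=|S||s_0|^{-2n}\ge C^{-1}\tau .
$$
Thus $|Df(x)^{-1}|\le C\tau^{1-2n}$. It follows that $|Df(x)^{-1}Df-I|\le\frac12$ on the $z$-ball of radius $C^{-1}\tau^{2n+2}$, for a larger $C$. There $f$ is injective, and its image contains the ball of radius $C^{-1}\tau^{4n+1}$ about $f(x)$. Since $2k>4n+1$, the lemma follows.
\end{proof}

\section{A priori estimates for the largest subsolution}

For a psh function $\varphi$ on $Y$, let $\mean_r\varphi(x)$ be its mean value on $B(x,r)$. This is continuous in $(x,r)$, and is increasing and convex in $\log r$. The Lelong number $\nu(\varphi,x)$ is the limit of its slope in $\log r$ as $r\to0$, so
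\begin{equation}\label{e-Lelong}
\nu(\varphi,x)=\inf_{r_1<r_2<\delta(x)}\frac{\mean_{r_2}\varphi(x)-\mean_{r_1}\varphi(x)}{\log(r_2/r_1)} .
\end{equation}
In particular it is upper semicontinuous under $L^1_{\loc}$ convergence of $\varphi$.

\subsection{A priori estimates for the sections}

Since $M$ may collapse at infinity, \eqref{e-finite} gives no pointwise bound for $|s_i|^2e^{-mU}$. We will use the following substitute. A psh weight $\mu$ on $M$ of degree $b>0$ is called {\it admissible} if
\begin{equation}\label{e-adm}
\mu+\ell+\lambda\le(b+m)U\quad\text{on }Y .
\end{equation}

\begin{lma}\label{l-admissible}
Let $y\in Y$. Then $\nu(U,y)=0$, and there are admissible weights with arbitrarily small Lelong number at $y$.
\end{lma}

\begin{proof}
Choose a smooth weight $\beta$ of degree one on $M\cup Y$ with $\beta\ge U$ and $\beta\ge\frac1m\log\sum|s_i|^2$. Exhaust $Y$ by smooth strictly pseudoconvex open sets $Y_j\Subset Y$. For every smooth $F>0$ on $\overline Y_j$, the Dirichlet problem
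\begin{equation}\label{e-Dir}
\det Lu=Fe^u\ \text{ in }Y_j,\qquad u=\beta\ \text{ on }\partial Y_j
\end{equation}
has a strictly psh solution in $C^\infty(\overline Y_j)$. See \cite{CKNS}, and \cite{GL} for manifolds; the subsolution required there is $\beta$ plus a large multiple of a strictly psh defining function. Let $\varphi_j$ be the solution with $F=1$.

{\it Step 1: a subsequence of $\varphi_j$ converges to $U$ in $L^1_{\loc}(Y)$.}
By Lemma \ref{l-sub}, $\varphi_j\ge U$ and the $\varphi_j$ are locally uniformly bounded above. So a subsequence converges to a subsolution $\varphi\ge U$ on $Y$.

Around a point of $R$ choose a closed coordinate polydisc $P=\overline{\mathbb D}^{n-1}\times\overline{\mathbb D}$ in $M$, with coordinates $z$, such that $P_0=\overline{\mathbb D}^{n-1}\times\partial\mathbb D$ does not meet $R$. For large $j$ we have $P_0\subset Y_j$ and $(\varphi_j)_z\le C$ on $P_0$. Consider the part of a disc $\{z'\}\times\mathbb D$ which lies in $Y_j$. By Lemma \ref{l-envelope}(i) its closure does not meet $R$, so its boundary lies in $P_0\cup\partial Y_j$. The maximum principle gives
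$$
(\varphi_j)_z\le\max\{C,\sup_P\beta_z\}\quad\text{on }P\cap Y_j .
$$
So the weight $\varphi|_{M'}$ is locally bounded above near $R$, and extends to a subsolution on $M$. By maximality, $\varphi=U$.

{\it Step 2: an auxiliary equation.}
For $A>0$ put $\psi=\frac1m(\ell+\lambda)-A$. Let $0\le\eta\le1$ be smooth, with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Let $u_j$ solve \eqref{e-Dir} with
$$
F=1+2^n\eta(\psi-\varphi_j)e^{\psi-\varphi_j}.
$$
Since $F\ge1$, we have $u_j\le\varphi_j$. We claim that
\begin{equation}\label{e-u-psi}
u_j+\psi\le2\varphi_j .
\end{equation}
This holds on $\partial Y_j$. At a positive interior maximum of $u_j+\psi-2\varphi_j$ we would have $\psi-\varphi_j>\varphi_j-u_j\ge0$ and $Lu_j\le2L\varphi_j$. This gives the contradiction
$$
2^ne^{\varphi_j}\ge\det Lu_j>2^ne^{\psi-\varphi_j+u_j}>2^ne^{\varphi_j}.
$$

{\it Step 3: the limit.}
Since $u_j\le\varphi_j$ with equality on $\partial Y_j$, Stokes' theorem gives $\int_{Y_j}(\ddb\varphi_j)^n\le\int_{Y_j}(\ddb u_j)^n$. Therefore
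\begin{equation}\label{e-mass}
\int_{Y_j}(e^{\varphi_j}-e^{u_j})\le\int_{Y_j}(F-1)e^{u_j}\le2^n\int_{\{\psi>U-1\}}e^\psi\le2^ne^{m-1-mA}I_0 .
\end{equation}
In the last step we used that $e^\psi\le e^{m-1}e^{m\psi-(m-1)U}$ on the domain of integration, and that $Y\setminus M'$ has measure zero.

The first integrand in \eqref{e-mass} is nonnegative. So for large $A$ the integrals of $e^{u_j}$ over a fixed ball stay away from zero, and a subsequence of $u_j$ converges in $L^1_{\loc}(Y)$ to a psh function $u^A$. By Step 1, \eqref{e-u-psi} and Fatou's lemma,
$$
u^A\le U,\qquad u^A+\psi\le2U,\qquad\int_Y(e^U-e^{u^A})\le Ce^{-mA}.
$$
By the first inequality, $u^A$ extends across $R$ to a psh weight of degree one on $M$. By the second, $m(u^A-A)$ is admissible with $b=m$, and $\nu(u^A,y)\ge2\nu(U,y)$. By the third and the compactness of psh functions, $u^A\to U$ in $L^1_{\loc}(Y)$ as $A\to\infty$. Hence $\limsup\nu(u^A,y)\le\nu(U,y)$. We conclude that $\nu(U,y)=0$ and $\nu(u^A,y)\to0$.
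\end{proof}

\subsection{A priori estimates for the Laplacian of $U$}

Let $\mu$ be admissible of degree $b$. Put
$$
N=\alpha(b+m)+k,\qquad C_0=8+2nN+nk\log(nk),
$$
and let $0<c\le\frac1{2N}$. On $Y$ define
$$
V=(1-Nc)U+c\alpha\mu,\qquad\rho=\log\Big(\frac3\delta+\frac1{\sqrt c}\Big),
$$
and
\begin{equation}\label{e-W}
W(x)=\inf_{0<r\le e^{-\rho(x)}}\Big\{\mean_rV(x)+c\Big(\frac r{\sqrt c}+re^{\rho(x)}-\log\frac r{\sqrt c}\Big)\Big\}.
\end{equation}
Note that $e^{-\rho}\le\min\{\sqrt c,\delta/3\}$ and $W\ge V$. The following is the main estimate of the paper.

\begin{prop}\label{p-key}
The function $W$ is psh, and
$$
\Xi=W+c(\alpha\ell+\lambda)-C_0c
$$
is a subsolution on $Y$.
\end{prop}

\begin{proof}
{\it Step 1: reduction to smooth data.}
The functions $V$ and $\rho$ are psh, and they satisfy
\begin{align}
\det LV&\ge(1-Nc)^ne^U,\label{e-data1}\\
V+c\alpha\ell&\le(1-kc)U-c\alpha\lambda,\label{e-data2}\\
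36c\tr L\rho&\ge\sqrt c\,e^\rho-3.\label{e-data3}
\end{align}
The first inequality holds because $U$ is a subsolution, and the second is \eqref{e-adm}. For the third, note that $\delta$ is $1$-Lipschitz. It decreases with unit speed along some radius of each maximal ball, so $|\nabla\delta|=1$ almost everywhere. Now $\rho$ is a convex increasing function of the psh function $-\log\delta$, with second derivative $a/(1+a)^2$, where $a=3\sqrt c/\delta=\sqrt c\,e^\rho-1$. Hence
$$
36c\tr L\rho\ge\frac{9c}{\delta^2}\cdot\frac a{(1+a)^2}=\frac{a^3}{(1+a)^2}\ge a-2 .
$$

The assertion is local. Fix $x_0\in Y$, let $\delta_0=\delta(x_0)$, and consider $x\in B(x_0,\delta_0/4)$. Then $e^{-\rho(x)}<\delta_0/2$. The expression in \eqref{e-W} is increasing for $r\ge e^{-\rho(x)}$, so we may take the infimum over $0<r<\delta_0/2$.

Replace $U,\mu,\rho$ by their standard mollifications in the Euclidean ball $B(x_0,\delta_0)$. Then \eqref{e-data1} persists by Lemma \ref{l-sub}(i), \eqref{e-data2} persists because $\ell$ is pluriharmonic and $\lambda$ is psh, and \eqref{e-data3} persists by Jensen's inequality. The corresponding functions $W$ decrease to the original one. By Lemma \ref{l-sub}(i) it is enough to treat smooth $U,V,\rho$ satisfying \eqref{e-data1}--\eqref{e-data3}.

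{\it Step 2: the Levi form of $W$.}
Let $\langle\cdot\rangle$ denote the average over $\zeta$ in the unit ball of $\C^n$. For $\tau\in\C$ with $0<|\tau|<\delta_0/2$ put
$$
\Phi(x,\tau)=\langle V(x+\tau\zeta)\rangle+c\Big(\frac{|\tau|}{\sqrt c}+|\tau|e^{\rho(x)}-\log\frac{|\tau|}{\sqrt c}\Big).
$$
This is a smooth psh function. It depends on $\tau$ only through $s=\log|\tau|$, it has $\Phi_{ss}>0$, and it tends to $+\infty$ as $s\to-\infty$. So it has a unique minimum at $|\tau|=r=r(x)$, which is smooth in $x$. Fix $x$ and put $t=r/\sqrt c$. The equation $\Phi_s=0$ reads
\begin{equation}\label{e-critical}
c^{-1}r\partial_r\mean_rV+t+re^\rho=1,
\end{equation}
and all three terms are nonnegative.

Implicit differentiation gives $W_{i\bar j}=\Phi_{i\bar j}-\Phi_{is}\Phi_{s\bar j}/\Phi_{ss}$. In other words, $Q=LW(x)$ is given by
$$
Q(\xi)=\min_{\sigma\in\C}L\Phi(x,r)(\xi,\sigma).
$$
Put $G_\zeta=LV(x+r\zeta)$. The Levi form of $\sqrt c\,|\tau|$ is $|\sigma|^2/(4t)$, and that of $|\tau|e^\rho$ is at least $re^\rho L\rho(\xi)$. Thus
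\begin{equation}\label{e-Q}
Q(\xi)\ge\min_\sigma\Big\{\langle G_\zeta(\xi+\sigma\zeta)\rangle+\frac{|\sigma|^2}{4t}\Big\}+cre^\rho L\rho(\xi).
\end{equation}
In particular $W$ is psh. Write $\bar U=\mean_rU(x)$. By Lemma \ref{l-Szego} and \eqref{e-data1},
\begin{equation}\label{e-detQ}
\det Q\ge D:=(1-Nc)^ne^{\bar U}.
\end{equation}

{\it Step 3: a small radius forces a large eigenvalue.}
We claim that
\begin{equation}\label{e-trace}
t^{-1}\le324(1+\tr Q).
\end{equation}
One of the three terms in \eqref{e-critical} is at least $\frac13$. If $t\ge\frac13$, the claim is clear. If $re^\rho\ge\frac13$, then $\sqrt c\,e^\rho\ge\frac1{3t}$. By \eqref{e-Q} and \eqref{e-data3} we get $108\tr Q\ge\frac1{3t}-3$, which gives the claim.

Suppose finally that $r\partial_r\mean_rV\ge\frac c3$. Put $T=\langle\tr G_\zeta\rangle$. Integration by parts gives
$$
r\partial_r\mean_rV=2r^2\langle(1-|\zeta|^2)\tr G_\zeta\rangle\le2r^2T .
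$$
So $T^{-1}\le6t^2\le6t$. Since $\langle G_\zeta(\zeta)\rangle\le T$, the triangle and Cauchy-Schwarz inequalities give, for all $\sigma$,
\begin{align*}
\langle G_\zeta(\xi)\rangle&\le\Big(\langle G_\zeta(\xi+\sigma\zeta)\rangle^{1/2}+T^{1/2}|\sigma|\Big)^2\\
&\le(1+4tT)\Big(\langle G_\zeta(\xi+\sigma\zeta)\rangle+\frac{|\sigma|^2}{4t}\Big).
\end{align*}
By \eqref{e-Q}, $\tr Q\ge T/(1+4tT)\ge1/(10t)$. This proves \eqref{e-trace}.

{\it Step 4: the subsolution inequality.}
Let $\sigma_{n-1}(Q)=\det Q\cdot\tr Q^{-1}$, and put
$$
\Gamma=\frac{e^{-2\lambda}\sigma_{n-1}(Q)}D,\qquad\Gamma_1=\max\{\Gamma,1\},\qquad H=\bar U+2n\lambda .
$$
Here $\lambda=\lambda(x)\ge0$. For positive definite $Q$ we have the elementary inequalities
$$
\sigma_{n-1}(Q)^n\ge(\det Q)^{n-1},\qquad\sigma_{n-1}(Q)^{n-1}\ge(\det Q)^{n-2}\tr Q .
$$
Together with \eqref{e-detQ} and $D\le e^{\bar U}$, they give $e^{-H}\le\Gamma^n$ and $e^{-H}\tr Q\le\Gamma^{n-1}$. So by \eqref{e-trace},
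\begin{equation}\label{e-loss}
t^{-1}e^{-kH}\le324\,e^{-(k-1)H}\big(e^{-H}+e^{-H}\tr Q\big)\le648\,\Gamma_1^{nk}.
\end{equation}
Average \eqref{e-data2} over $B(x,r)$, and use $\mean_r\ell=\ell$ and $\mean_r\lambda\ge\lambda$. Since $\alpha-1=2nk$ and $t+re^\rho\le1$, we obtain from \eqref{e-loss}
\begin{equation}\label{e-Xi-upper}
\begin{split}
\Xi(x)&\le\bar U+c\big(-kH+\log t^{-1}+1-C_0\big)\\
&\le\bar U+c\big(nk\log\Gamma_1+8-C_0\big).
\end{split}
\end{equation}
On the other hand, $L\Xi\ge Q+ce^{-2\lambda}I$ by \eqref{e-ell}. Hence
$$
\det L\Xi\ge\det Q+ce^{-2\lambda}\sigma_{n-1}(Q)\ge D(1+c\Gamma).
$$
Since $cnk\le1$, concavity of the logarithm gives
$$
\log(1+c\Gamma)\ge cnk\log\Big(1+\frac\Gamma{nk}\Big)\ge cnk\log\frac{\Gamma_1}{nk}.
$$
Also $\log(1-Nc)\ge-2Nc$. Therefore
$$
\log\det L\Xi(x)\ge\bar U+c\big(nk\log\Gamma_1-nk\log(nk)-2nN\big).
$$
By \eqref{e-Xi-upper} and the choice of $C_0$, the right side is at least $\Xi(x)$.
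\end{proof}

We now compare $\Xi$ with $U$.

\begin{lma}\label{l-compare}
We have $\Xi\le U$ on $Y$. Moreover, $\mu'=c^{-1}\Xi-\ell-\lambda$ is an admissible weight of degree $c^{-1}-m$.
\end{lma}

\begin{proof}
The psh weight $V$ on $M$ has degree $a=1-c(\alpha m+k)$. Regard $W|_{M'}$ as a weight of the same degree. By \eqref{e-ell},
$$
c\mu'=W+ck\log|S|^2-C_0c,\qquad\Xi=c\mu'+c\log\sum_i|s_i|^2 .
$$
These are psh weights on $M'$, of degrees $1-cm$ and $1$.

Let $(P,z)$ and $x$ be as in Lemma \ref{l-radius}. For a small fixed $\e>0$, the radius $r=\e|S_z(x)|^{2k}$ is allowed in \eqref{e-W}, and $B(x,r)\Subset P\setminus R$. The function $V_z-V=a\log|\det(\partial f/\partial z)|^2$ is pluriharmonic there, so it equals its own mean value. Hence
$$
W_z(x)\le\sup_PV_z+c\Big(2+\log\frac{\sqrt c}r\Big)\le C-ck\log|S_z(x)|^2 .
$$
So $\mu'$ and $\Xi$ are locally bounded above near $R$, and they extend to psh weights on $M$. By Proposition \ref{p-key}, $\Xi$ is a subsolution on $M$. Thus $\Xi\le U$ on $M'$, and hence on $Y$. This inequality is \eqref{e-adm} for $\mu'$, whose degree is at least $2N-m>0$.
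\end{proof}

\begin{cor}\label{c-mean}
Let $\mu$ be admissible, and put
$$
w=NU-\alpha\mu-\alpha\ell-\lambda+C_0 .
$$
If $x\in Y$ and $\mu(x)>-\infty$, then $0\le w(x)<\infty$. Moreover, for each $0<c\le\frac1{2N}$ there is $r$ such that
$$
\sqrt c\,e^{-w(x)}\le r\le\frac{\delta(x)}3,\qquad\mean_rU(x)-U(x)\le2c\,w(x).
$$
\end{cor}

\begin{proof}
By \eqref{e-adm}, $U(x)$ and $V(x)$ are finite. So the infimum in \eqref{e-W} is attained at some $r$. The inequality $\Xi(x)\le U(x)$ gives
$$
\big(\mean_rV(x)-V(x)\big)+c\log\frac{\sqrt c}r\le c\,w(x).
$$
Both terms on the left are nonnegative, and $\mean_rV-V\ge\frac12(\mean_rU-U)$.
\end{proof}

\begin{cor}\label{c-Laplacian}
$U$ and its Euclidean Laplacian are locally bounded on $Y$.
\end{cor}

\begin{proof}
Fix $y\in Y$. We first find an admissible weight which is bounded near $y$. By Lemma \ref{l-admissible} there is an admissible $\mu$ with $\alpha\nu(\mu,y)<1$. Take $c=\frac1{2N}$. Since $\nu(U,y)=0$, we have $\nu(V,y)<c$. So for some $r_1<r_2$, the quotient in \eqref{e-Lelong} for $V$ is less than $c$ at $y$, and hence at all $x$ near $y$. By convexity,
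$$
\mean_rV(x)-c\log r\ge\mean_{r_1}V(x)-c\log r_1\quad\text{for }r\le r_1 .
$$
Also $\mean_rV\ge\mean_{r_1}V$ for $r\ge r_1$. Thus $W$ is bounded below near $y$. By Lemma \ref{l-compare}, $U$ and the admissible weight $\mu'$ are bounded near $y$.

Now apply Corollary \ref{c-mean} to $\mu'$. The corresponding function $w$ does not depend on the parameter $c$ in that corollary, and $w\le\Lambda$ near $y$ for some constant $\Lambda$. Given a small $r$, take $c=r^2e^{2\Lambda}$. Since mean values increase with the radius,
$$
0\le\mean_rU-U\le2\Lambda e^{2\Lambda}r^2\quad\text{near }y .
$$
As $r\to0$, $r^{-2}(\mean_rU-U)$ converges as a distribution to a positive multiple of the Laplacian of $U$. The corollary follows.
\end{proof}

\section{Existence of the K\"ahler-Einstein metric}

With these estimates we can prove the first part of Theorem \ref{t-general}.

\begin{thm}\label{t-existence}
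Assume (1) and (2). Then $U$ is smooth on $M$ and on $Y$, and $g=\ddb U$ is a K\"ahler metric with $g^n=e^U$ and $\Ric(g)=-g$. It has properties (a) and (b) of Theorem \ref{t-main}.
\end{thm}

\begin{proof}
By Corollary \ref{c-Laplacian}, $U\in W^{2,q}_{\loc}(Y)$ for all $q<\infty$. So $U$ is of class $C^1$, and at almost every point it has a second order Taylor expansion given by its weak derivatives.

Suppose that $\det LU(x)>e^{U(x)}$ at such a point $x\in M'$. Let $P$ be the Taylor polynomial, and put
$$
v=P-2\e|z-x|^2+\e r^2 .
$$
Choose first $\e$ and then $r$ small. Then $v$ is a subsolution on $B(x,2r)\subset M'$, and $v<U$ near $\partial B(x,r)$. Replacing $U$ by $\max\{U,v\}$ on $B(x,r)$ gives a subsolution on $M$ which is larger than $U$ at $x$. This is impossible. Hence $\det LU=e^U$ almost everywhere on $Y$. Since $U\in W^{2,n}_{\loc}$, the equation also holds in the pluripotential sense.

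We use the following theorem of Y.~Wang \cite{Wang}. A continuous psh weak solution of $\det Lu=F$ with bounded Laplacian, where $F$ is positive and H\"older continuous, has locally H\"older continuous second derivatives. It applies to $U$ with $F=e^U$. By the Schauder estimates, $U$ is smooth and strictly psh on $Y$. The point $p\in M'$ was an arbitrary point of $M$, and $U$ does not depend on the choice of $s_0,\dots,s_n$. So $U$ is a smooth solution of \eqref{e-KE} on all of $M$.

If $\Ric(h_1)\le-h_1$, then $\log h_1^n$ is a subsolution, so $h_1^n\le g^n$. Two solutions of \eqref{e-KE} with this property have the same volume form, so they are equal. This proves (a). If $g_1$ is as in (b), then $g_1^n\le g^n$ by (a). Since $g_1$ is complete, Yau's Schwarz lemma for volume forms \cite{YauS,MY} gives $g^n\le g_1^n$. Hence $g=g_1$.
\end{proof}

\begin{rem}
The metric $g$ itself satisfies the Schwarz lemma for volume forms. Let $F:M\to(M_1,h_1)$ be a holomorphic map to a Hermitian manifold of the same dimension with $\Ric(h_1)\le-h_1$. Then $F^*h_1^n\le g^n$, because $\log F^*h_1^n$ is either identically $-\infty$ or a subsolution.
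\end{rem}

\section{Behaviour at infinity}

In this section $\Delta=\tr_g\ddb$. By \cite[Theorem 6.2]{Grig}, the following implies property (c). It therefore completes the proofs of Theorems \ref{t-main} and \ref{t-general}.

\begin{thm}\label{t-stochastic}
Assume (1) and (2). If $v\in C^2(M)$ is bounded and $\Delta v\ge v\ge0$, then $v=0$.
\end{thm}

We first construct an exhaustion function on $Y$.

\begin{lma}\label{l-exhaustion}
There are $C_1>0$ and a psh function $\psi$ on $Y$ such that $\hat w=C_1U-\psi$ is nonnegative and has relatively compact sublevel sets in $Y$.
\end{lma}

\begin{proof}
Fix an admissible $\mu$ and take $c=\frac1{2N}$. For $x$ with $\mu(x)>-\infty$, let $w(x)$ and $r=r(x)$ be given by Corollary \ref{c-mean}. Put
$$
I(x)=\int_{B(x,r)}e^{\ell+\lambda-(m-1)U}.
$$
The same integral over $Y$ equals $I_0<\infty$, by \eqref{e-finite}. The mean value inequality and Jensen's inequality give
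$$
(\ell+\lambda)(x)-(m-1)\mean_rU(x)\le\log I(x)+2n\,w(x)+C .
$$
Also $\mean_rU(x)\le U(x)+w(x)$. So for a suitable constant $C'$,
$$
\hat w:=(m-1)U-\ell-\lambda+(2n+m-1)w+C'\ge\log(I_0/I)\ge0 .
$$
This function has the required form, and it equals $+\infty$ where $\mu=-\infty$.

Suppose that $B(x,r)$ contains a point $y$ of a compact set $K\subset Y$. Since $r\le\delta(x)/3$, we have $\delta(y)\ge2r$. So $x$ lies in the compact set $\bigcup_{y\in K}\overline B(y,\delta(y)/2)$. Thus when $x$ leaves every compact set, so does $B(x,r)$. Then $I(x)\to0$ and $\hat w(x)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-stochastic}]
Recall that $g$ is a smooth metric on $Y$. Let $\chi_j$ be as in Lemma \ref{l-envelope}(iii), and let $0\le\eta\in C_c^\infty(Y)$. Testing $\Delta v\ge0$ against $(\eta\chi_j)^2v$ gives
$$
\int(\eta\chi_j)^2|\nabla v|^2\le4\int v^2|\nabla(\eta\chi_j)|^2\le C .
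$$
So $\chi_jv$ is bounded in $W^{1,2}_{\loc}(Y)$, and $v|_{M'}$ defines an element of $W^{1,2}_{\loc}(Y)$. Testing against $\eta\chi_j$ and letting $j\to\infty$ shows that $\Delta v\ge v$ weakly on $Y$.

Let $\e>0$, $a=\e^{-1}\sup v$ and $\hat w_a=\min\{\hat w,a\}$. Then
$$
\hat w_a=C_1U-\max\{\psi,C_1U-a\},
$$
and the last term is a locally bounded psh function. So $\hat w_a\in W^{1,2}_{\loc}(Y)$ and $\Delta\hat w_a\le nC_1$. The function $v_\e=v-\e\hat w_a-\e nC_1$ therefore satisfies $\Delta v_\e\ge v_\e$ weakly. By Lemma \ref{l-exhaustion}, $v_\e^+$ has compact support in $Y$. Testing against $v_\e^+$ gives $v_\e^+=0$.

Thus $v\le\e(\hat w+nC_1)$ almost everywhere. Letting $\e\to0$ gives $v=0$ almost everywhere on $M'$, and hence on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-singular}]
We check (1) and (2) on the regular part $M$ of $X\subset D$, where $D\subset\C^d$ is the given domain. The induced Euclidean metric $\omega_e$ has $\Ric(\omega_e)\le0$. Put $h=\e e^{|z|^2/n}\omega_e$. Since $D$ is bounded, $-\Ric(h)\ge\omega_e\ge h$ for small $\e$. This is (1).

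For (2) we use the standard construction going back to Grauert \cite{Grauert}. Let $\phi\ge0$ be a smooth psh exhaustion function of $D$. The singular set of $X$ is the common zero set of finitely many $F_i\in\mathcal O(D)$. Put $u=\log\sum|F_i|^2$. Let $\chi$ be smooth, convex and increasing on $\mathbb R$, with $\chi(s)=-\log(-s)$ for $s\le-1$. Take $\Omega=e^{\phi^2+\chi(u)}h^n$. Then $-\Ric(\Omega)$ is a K\"ahler metric for which $\phi$ and $\log\max\{-u,1\}$ are Lipschitz. Their sum is proper on $M$, so this metric is complete.
\end{proof}

Finally we show that stochastic completeness cannot be improved to geodesic completeness in Theorem \ref{t-main}. In particular, the completeness statement in \cite[Theorem 1.3]{HLT} does need some assumption beyond the negativity of the Ricci curvature.

\begin{prop}\label{p-example}
The punctured ball $M=\{0<|z|<1\}\subset\C^n$, $n\ge2$, has a complete Hermitian metric $h$ with $\Ric(h)\le-h$. It has no complete K\"ahler-Einstein metric with negative scalar curvature.
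\end{prop}

\begin{proof}
Put $\tau=-\log|z|^2$ and
$$
h=\frac{|z|^{2n/(n-1)}}\tau\,\ddb\log|z|^2+\frac{\sqrt{-1}\,\partial\tau\wedge\bar\partial\tau}{\tau^2}.
$$
Without the factor $|z|^{2n/(n-1)}<1$, this is the form $\ddb(-\log\tau)$. The Euclidean eigenvalues of $h$ are $|z|^{2/(n-1)}\tau^{-1}$, with multiplicity $n-1$, and $|z|^{-2}\tau^{-2}$. So $\det h=\tau^{-n-1}$, and
$$
-\Ric(h)=(n+1)\ddb(-\log\tau)\ge h .
$$
The function $\log\tau$ is proper on $M$ and $|\partial\log\tau|_h=1$. Hence $h$ is complete.

Since $n\ge2$, psh functions on $M$ extend across the origin. So $M$ and the ball have the same subsolutions, and $g$ extends smoothly to the ball. Thus $g$ is incomplete on $M$, and (b) gives the last assertion. That assertion also follows from \cite{MY}.
\end{proof}

\appendix

\section{Some basic facts on subsolutions}

For a semipositive Hermitian matrix $G$ we have $n(\det G)^{1/n}=\inf\tr(AG)$, where the infimum is over positive Hermitian $A$ with $\det A=1$. The singular part of the complex Hessian of a psh function is semipositive. So in a chart, a psh function $\varphi$ is a subsolution if and only if
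\begin{equation}\label{e-linear}
A^{i\bar j}\partial_i\partial_{\bar j}\varphi\ge ne^{\varphi/n}
\end{equation}
as distributions, for all such constant $A$.

\begin{lma}\label{l-sub}
\begin{enumerate}
\item[(i)] Mollifications of subsolutions in a chart are subsolutions. So is the maximum of two subsolutions. So is the psh limit in $L^1_{\loc}$ of subsolutions which are locally uniformly bounded above.
\item[(ii)] Let $D$ be a relatively compact open subset of a Riemann domain, and let $\varphi$ be a subsolution near $\overline D$. Let $v\in C^2(D)$ be psh with $\det Lv=e^v$. Suppose that either $v\in C(\overline D)$ and $v\ge\varphi$ on $\partial D$, or $v\to+\infty$ at $\partial D$. Then $\varphi\le v$. In particular, a subsolution on a Euclidean ball $B(x,r)$ satisfies $e^{\varphi(x)}\le(n+1)^nr^{-2n}$.
\item[(iii)] If a connected complex manifold has a subsolution, then it has a largest one.
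\end{enumerate}
\end{lma}

\begin{proof}
(i) Inequality \eqref{e-linear} is preserved under mollification by Jensen's inequality, and under the stated limits by dominated convergence. For the maximum we may therefore assume that $\varphi_1,\varphi_2$ are smooth. A regularized maximum with parameter $\e$ satisfies \eqref{e-linear} with right side $n\exp\big((\max\{\varphi_1,\varphi_2\}-2\e)/n\big)$. Let $\e\to0$.

(ii) Let $\varphi^\e$ be the mollifications, which decrease to $\varphi$. At an interior maximum of $\varphi^\e-v$ we have $L\varphi^\e\le Lv$, and so $\varphi^\e\le v$ there. This settles the second case. In the first case we also use that $\lim_{\e\to0}\max_{\partial D}(\varphi^\e-v)\le0$, by compactness. For the last assertion take, for $r'<r$,
$$
e^v=(n+1)^nr'^2\big(r'^2-|z-x|^2\big)^{-n-1}.
$$

(iii) By (ii), subsolutions are locally uniformly bounded above. By (i) and Choquet's lemma, the upper semicontinuous regularization of their supremum is the $L^1_{\loc}$ limit of an increasing sequence of subsolutions. So it is a subsolution.
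\end{proof}

\section{A determinant inequality}

The following is an elementary inequality of Szeg\H{o} type; compare the matrix theory in \cite{WM}. As before, $\langle\cdot\rangle$ is the average over the unit ball of $\C^n$.

\begin{lma}\label{l-Szego}
Let $G_\zeta$, $|\zeta|\le1$, be a continuous family of positive definite Hermitian forms on $\C^n$. Then the Hermitian form
$$
Q_0(\xi)=\min_{\sigma\in\C}\langle G_\zeta(\xi+\sigma\zeta)\rangle
$$
satisfies $\log\det Q_0\ge\langle\log\det G_\zeta\rangle$.
\end{lma}

\begin{proof}
Let $[\,\cdot\,]$ denote the average over $\omega$ in the unit circle. For $\zeta\ne0$ put
$$
Q_\zeta(\xi)=\min_\sigma\,[G_{\omega\zeta}(\xi+\sigma\omega\zeta)].
$$
By rotation invariance, $Q_0\ge\langle Q_\zeta\rangle$. Since $\log\det$ is concave, it is enough to show that $\log\det Q_\zeta\ge[\log\det G_{\omega\zeta}]$.

Choose unitary coordinates in which $\zeta$ is a multiple of $e_1$. For a semipositive Hermitian form $G$ put $G'(\xi')=\inf_{\xi_1}G(\xi_1,\xi')$, so that $\det G=G(e_1)\det G'$. Adding $\sigma\omega\zeta$ changes only the first coordinate. Hence $Q_\zeta'\ge[G'_{\omega\zeta}]$, and by concavity
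$$
\log\det Q'_\zeta\ge[\log\det G'_{\omega\zeta}].
$$
Next, $[\log|1+\sigma\omega|^2]\ge0$ for every $\sigma$, by subharmonicity. So Jensen's inequality gives
$$
\log Q_\zeta(e_1)=\min_\sigma\log\big[G_{\omega\zeta}(e_1)|1+\sigma\omega|^2\big]\ge[\log G_{\omega\zeta}(e_1)].
$$
Adding the last two inequalities proves the lemma.
\end{proof}

\end{document}
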